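\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\bu{\mathbf{u}}
\newcommand\bp{\mathbf{p}}
\newcommand\eps{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Sharp well-posedness for Fokas--Lenells]{Sharp global well-posedness for the Fokas--Lenells equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

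\begin{abstract}
The Fokas--Lenells equation is shown to be globally well-posed in $H^s(\R)$ if and only if $s>\frac12$. It is also globally well-posed in the scale-invariant space $\dot H^1(\R)$. The data may be of any size and are subject to no weighted or spectral conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Fokas--Lenells equation
\begin{equation}\tag{FL}\label{FL}
u_{xt}+u-i|u|^2u_x=0,\qquad u:\R\times\R\to\C,
\end{equation}
is an integrable model for short pulses in optical fibers \cite{Fok,Len,LF}. Its other customary forms are recalled in subsection~\ref{SS:models}.

To turn \eqref{FL} into an evolution equation, one must invert $\partial_x$. The linear group velocity $\xi^{-2}$ is then unbounded at low frequency. Moreover, the nonlinearity $\partial_x^{-1}(|u|^2u_x)$ need not decay, even when $u\in C^\infty_c(\R)$. The existing theory on the line avoids these difficulties by using inverse scattering in weighted spaces. To our knowledge, not even local well-posedness has been established in any space $H^s(\R)$. The next two theorems decide the question for every $s$.

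\begin{theorem}\label{T:main}
Let $s>\frac12$. For each $u_0\in H^s(\R)$ there is a distributional solution $u\in C(\R;H^s)$ of \eqref{FL} with $u(0)=u_0$. It is unique in $C(I;H^s)$ for every interval $I\ni0$, and the map $(t,u_0)\mapsto u(t)$ is continuous from $\R\times H^s$ to $H^s$. The energy
\begin{equation}\label{energy}
E(u)=\int |u|^2+\tfrac12|u|^2\Im(\bar uu_x)\,dx
\end{equation}
is conserved.
\end{theorem}

\begin{theorem}[Norm inflation]\label{T:ill}
There are solutions $u_n$ of \eqref{FL} with $u_n(0)\in C_c^\infty(\R)$ and $\|u_n(0)\|_{H^{1/2}}\to0$ such that
\[
\sup_{0\le t\le T}\|u_n(t)\|_{H^\sigma}\to\infty\quad\text{for every $T>0$ and every $\sigma\in\R$.}
\]
\end{theorem}

The threshold $s=\frac12$ concerns high frequencies. At low frequencies the natural limit is set by the symmetry
\[
u(t,x)\mapsto \rho^{-1/2}u(t/\rho,\rho x),\qquad \rho>0,
\]
which preserves the $L^2$ norm of $q:=u_x$. This norm is also formally conserved, because
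\begin{equation}\label{mass}
\partial_t|q|^2+\partial_x|u|^2=0.
\end{equation}
We will deduce Theorem~\ref{T:main} from a result that reaches this critical level. Since $q$ determines $u$ only up to a function of time, a condition at spatial infinity is appropriate.

\begin{definition}\label{D:sol}
Let $\frac12<s\le1$ and let $I$ be a compact interval. An \emph{$s$-solution} on $I$ is a function $u\in L^2_{\rm loc}(I\times\R)$ with $u_x\in C(I;H^{s-1}(\R))$ that solves \eqref{FL} in distributions and satisfies
\begin{equation}\label{BC}
\lim_{|x|\to\infty}\int_I|u(t,x)|^2\,dt=0.
\end{equation}
A \emph{global} $s$-solution is one that has these properties for every $I$.
\end{definition}

The first two conditions place $u$ in $L^2(I;H^s_{\rm loc})$, so that both $|u|^2u_x$ and \eqref{BC} make sense. Condition \eqref{BC} is automatic when $u\in C(I;H^s)$.

\begin{theorem}\label{T:crit}
Let $\frac12<s\le1$. For each $q_0\in H^{s-1}(\R)$ there is a global $s$-solution with $u_x(0)=q_0$, and it is the only such $s$-solution on any $I\ni0$. The map $(t,q_0)\mapsto u_x(t)$ is continuous from $\R\times H^{s-1}$ to $H^{s-1}$. If $s=1$, then $\|u_x(t)\|_{L^2}$ is conserved.
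\end{theorem}

The case $s=1$ is global well-posedness in $\dot H^1(\R)$.

\subsection{Prior work}
The equation was derived by Fokas \cite{Fok} through bi-Hamiltonian methods and by Lenells \cite{Len} from nonlinear optics. Its Lax pair and inverse scattering transform were developed in \cite{LF}. The periodic problem was treated by Fokas and Himonas \cite{FH}.

On the line, Cheng and Fan considered data in $H^3\cap H^{2,1}$, where $H^{2,1}$ denotes $H^2$ with the weight $1+|x|$. They first excluded both eigenvalues and spectral singularities \cite{CF1}, and then allowed eigenvalues \cite{CF2}. The strongest result known to us is that of Li, Cheng, and Fan \cite{LCF}, which removes all spectral restrictions in the same space. For related applications of inverse scattering, see \cite{NZW,YZZ}. We do not use these results, and we make no claims about weighted norms. The sine-Gordon equation in light-cone coordinates has the same type of singular dispersion; for its small-data theory, see \cite{PS}.

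In the variable $q$, equation \eqref{FL} is the first negative flow of the Kaup--Newell hierarchy \cite{KN1}, which also contains the derivative nonlinear Schr\"odinger equation. For that equation, the large-data problem was solved in $H^{1/2}$ by Bahouri and Perelman \cite{BP} and in $L^2$ by Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an \cite{HKNV}. The latter work rests on the theorem of \cite{HKV}, which prevents the $L^2$ norm of Schwartz solutions from moving to high frequencies. For \eqref{FL} the danger lies at low frequencies instead, and even the linearized flow fails to preserve Schwartz space.

\subsection{Description of the method}
We regard $x$ as the evolution variable. The integrating factor $\exp(-i\int_0^t|u|^2)$, familiar from nonlinear Dirac equations \cite{Can,Del}, converts \eqref{FL} into an ordinary differential equation for $u(\cdot,x)\in L^2(0,T)$, driven by the initial data. When $s>\frac12$, this equation falls within the theory of Young \cite{You} and Lyons \cite{Lyo}. In Section~\ref{S:x} we prove a local smoothing estimate from a renormalized form of \eqref{mass}. This yields a solution on $[0,T]\times\R$ that vanishes at $x=-\infty$. Prescribing data on the characteristics $t=0$ and $x=-\infty$ goes back to the work of Kaup and Newell on sine-Gordon \cite{KN3}.

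Two problems remain. First, part of the solution might move to zero frequency and so reach $x=+\infty$ in finite time. We exclude this in Section~\ref{S:tight}. For imaginary values of the spectral parameter, the Lax pair acts on a circle, and the resulting Pr\"ufer angle has zero increment around any rectangle in spacetime. On a long rectangle, the two short sides measure the escaping mass. The two long sides contribute little, on average over small spectral parameters, no matter how long they are. This last statement, Proposition~\ref{P:phase}, is the central estimate of the paper. Its proof combines a lower bound for a Jost function with the classical argument for Kolmogorov's theorem on conjugate functions. The importance of the argument of this Jost function for large data was recognized in \cite{BP,HKV}.

Second, the condition at $x=-\infty$ must determine the solution. We prove this in Section~\ref{S:unique} by adapting Bennewitz's proof \cite{Ben} of the local Borg--Marchenko theorem to the time part of the Lax pair. For earlier uses of Weyl functions in Goursat problems, see Sakhnovich \cite{Sak}.

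Continuous dependence then follows by combining tightness with local convergence, as in \cite{HKNV}. Section~\ref{S:energy} recovers $\|u\|_{L^2}$ from the energy, and Section~\ref{S:end} proves the three theorems.

\subsection{Equivalent models}\label{SS:models}
The equation was originally written as
\begin{equation}\label{orig}
iw_t-\mu w_{tx}+\gamma w_{xx}\pm|w|^2(w+i\mu w_x)=0,\qquad \mu,\gamma\in\R\setminus\{0\}.
\end{equation}
Substituting
\[
w(t,x)=|\gamma/\mu^3|^{1/2}\,e^{ix/\mu+2i\gamma t/\mu^2}\,v\bigl(\gamma t/\mu^3,\,x+\gamma t/\mu\bigr)
\]
turns \eqref{orig} into \eqref{FL} for either $v$ or $\bar v$. Hence \eqref{orig} is also globally well-posed in $H^s(\R)$ exactly when $s>\frac12$. The form used in \cite{LCF} is obtained from \eqref{FL} by $x\mapsto-x$.

If $\phi=\int_{-\infty}^x|q|^2$, then $(v_1,v_2)=e^{i\phi/2}(q,u)$ satisfies
\[
\partial_tv_1=-v_2+\tfrac i2|v_2|^2v_1,\qquad \partial_xv_2=v_1+\tfrac i2|v_1|^2v_2.
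\]
This is the massive Thirring model in light-cone coordinates; cf.\ \cite{KN2}. Theorem~\ref{T:crit} thus solves that model for arbitrary $L^2$ data on a single null line. The problem with $L^2$ data on a spacelike line was solved by Candy \cite{Can}.

\section{Preliminaries}

Unless stated otherwise, $\frac12<s\le1$ is fixed and implicit constants depend only on $s$. We write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices, $e_1,e_2$ for the standard basis of $\C^2$, and $|X|$ for the operator norm of a matrix $X$.

\subsection{Local Sobolev norms}
Let $f$ be a Hilbert-space-valued function on an interval $J$. For $s<1$, set
\[
[f]_J^2=\iint_{J\times J}\frac{|f(x)-f(y)|^2}{|x-y|^{1+2s}}\,dx\,dy,
\]
and let $\|f'\|_J^2$ denote the same integral restricted to $|x-y|\le1$. For $s=1$, both $[f]_J$ and $\|f'\|_J$ mean $\|f'\|_{L^2(J)}$. The squares of these quantities are superadditive in $J$ and continuous in its endpoints. By Plancherel's theorem, $\|q\|_\R\sim\|q\|_{H^{s-1}}$.

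For compact $J$ we also use the dilation-invariant quantities
\[
\ang f_J=|J|^{s-\frac12}[f]_J\qtq{and}\tn f_J=\sup_J|f|+\ang f_J.
\]
The second is a norm on $H^s(J)$, and $\tn{fg}_J\le\tn f_J\tn g_J$. We write $H^{s-1}(J)$ for the space of derivatives of functions in $H^s(J)$, with norm $\|\cdot\|_J$.

\begin{lemma}\label{L:norms}
Let $J$ be compact and let $h$ be scalar-valued. Then
\begin{gather}
\sup_{x,y\in J}|f(x)-f(y)|\lesssim\ang f_J\lesssim|J|^{\frac12}\|f'\|_{L^2(J)},\label{Sob}\\
\Bigl\langle\int^xg\,dh\Bigr\rangle_J\lesssim\tn g_J\ang h_J,\label{Young}\\
\ang h_J\lesssim\max\{1,|J|^{\frac12}\}\,\|h'\|_J.\label{long}
\end{gather}
Suppose $\mathcal J$ is a family of subintervals of an interval $K$ such that any two points of $K$ within distance $\ell$ lie in a common member. Then
\begin{equation}\label{patch}
\|h'\|_K^2\lesssim_\ell\sum_{J\in\mathcal J}\|h'\|_J^2.
\end{equation}
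\end{lemma}

\begin{proof}
For \eqref{Sob} and \eqref{Young} we may rescale to $J=[0,1]$. Then \eqref{Sob} is Sobolev embedding, and \eqref{Young} is the product estimate $H^s\cdot H^{s-1}\subset H^{s-1}$, applied to each coordinate of $g$.

The other two claims are trivial when $s=1$. For $s<1$, let $\omega(y)$ be the $L^2$ norm of $h(\cdot+y)-h$ over $K\cap(K-y)$. For each integer $m\ge1$ we have $\omega(y)\le m\,\omega(y/m)$, and so
\[
\int_0^L\omega(y)^2\,\frac{dy}{y^{1+2s}}\le m^{2-2s}\int_0^{L/m}\omega(y)^2\,\frac{dy}{y^{1+2s}}.
\]
Taking $K=J$, $L=|J|$, and $m=\lceil L\rceil$ gives \eqref{long}. Taking $L=1$ and $m=\lceil1/\ell\rceil$ gives \eqref{patch}.
\end{proof}

The integral in \eqref{Young} is defined by continuous extension from smooth functions. Consequently, it obeys the usual rules of calculus.

\subsection{Differential equations driven by $H^s$ functions}

\begin{lemma}\label{L:ODE}
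Let $F_0,F_1,F_2$ be maps from a complex Hilbert space to itself that are $C^2$ over $\R$. Assume that they and their first two derivatives are bounded on bounded sets. For $K=[a,b]$ and $h\in H^s(K)$, consider $H^s$ solutions of
\[
dy=F_0(y)\,dx+F_1(y)\,dh+F_2(y)\,d\bar h.
\]
Two solutions that agree at one point coincide. For any value of $y(a)$ there is a local solution, which extends to $K$ unless it becomes unbounded. Among solutions obeying a common bound on $K$, the map $(y(a),h)\mapsto y\in H^s(K)$ is continuous. If the $F_j$ are linear, then all solutions extend to $K$.
\end{lemma}

\begin{proof}
On bounded sets, the mean value theorem gives
\begin{multline*}
|F(y_1)-F(y_2)-F(z_1)+F(z_2)|\\
\le C|y_1-y_2-z_1+z_2|+C\bigl(|y_1-y_2|+|z_1-z_2|\bigr)\max_j|y_j-z_j|
\end{multline*}
for each $F=F_j$. Thus $y\mapsto F(y)$ is Lipschitz in the norm $\tn\cdot_J$ on bounded sets, uniformly in $J$.

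Now $\ang h_J\le|J|^{s-1/2}[h]_K$. By \eqref{Young}, the integral equation with initial point $x_0\in J$ is therefore a contraction on the unit ball about the constant $y(x_0)$, once $|J|$ is small in terms of $|y(x_0)|$ and $[h]_K$. Every $H^s$ solution lies in this ball if $J$ is small enough. All the claims follow by covering $K$ with overlapping intervals of this kind. In the linear case, their length need not depend on $y(x_0)$.
\end{proof}

\section{Local smoothing and the evolution in $x$}\label{S:x}

Fix $0<T\le1$ and let $\cH=L^2(0,T)$, with norm $\|\cdot\|$. For $\bu\in\cH$, define
\[
\Phi(t)=\int_0^t|\bu|^2\,d\tau\qtq{and}W(t)=\int_0^te^{-i\Phi}\bu\,d\tau.
\]
These are smooth maps from $\cH$ to $C([0,T])$ whose derivatives are bounded on bounded sets. If $N\ge1$ and $\|\bu\|,\|\tilde\bu\|\le N$, then
\begin{equation}\label{Lip}
|W|\le\|\bu\|,\qquad|\Phi-\tilde\Phi|\le2N\|\bu-\tilde\bu\|,\qquad|W-\tilde W|\le3N^2\|\bu-\tilde\bu\|.
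\end{equation}

Given a function $u(t,x)$, we write $\bu(x)=u(\cdot,x)$ and obtain functions $\Phi(t,x)$ and $W(t,x)$. Let $K$ be a compact interval. Fubini's theorem identifies $H^s(K;\cH)$ with $L^2(0,T;H^s(K))$. As $H^s(K)$ is an algebra, $\Phi$ and $W$ belong to $W^{1,1}(0,T;H^s(K))$ and depend continuously on $\bu\in H^s(K;\cH)$.

For an $s$-solution we have $q_t=-u+i|u|^2q$ in $L^1(0,T;H^{s-1}(K))$. Hence $\partial_t(e^{-i\Phi}q)=-W_t$, that is,
\begin{equation}\label{q}
q(t)=e^{i\Phi(t)}\bigl(q_0-W(t)\bigr).
\end{equation}
Writing $q_0=h'$, this says that
\begin{equation}\label{ODE}
d\bu=e^{i\Phi}\,(dh-W\,dx).
\end{equation}
Conversely, suppose that $\bu\in H^s(K;\cH)$ solves \eqref{ODE}. Then \eqref{q} defines a continuous curve in $H^{s-1}(K)$ that starts at $q_0$ and represents $u_x$. Differentiating it in $t$ gives \eqref{FL}.

The main estimate of this section is uniform in the length of the interval.

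\begin{proposition}[Local smoothing]\label{P:LS}
Let $K=[a,b]$, $\bu(a)\in\cH$, and $q_0\in H^{s-1}(K)$. Then \eqref{ODE} has a unique solution $\bu\in H^s(K;\cH)$. Both $\bu$ and $q\in C([0,T];H^{s-1}(K))$ depend continuously on $(\bu(a),q_0)$. With $\eta=\|\bu(a)\|+\|q_0\|_K$,
\begin{equation}\label{LS}
\sup_{x\in K}\|\bu(x)\|+\sup_{0\le t\le T}\Bigl(\|W(t)\|_{L^2(K)}+\|q(t)\|_K\Bigr)\le C(\eta)\,\eta,
\end{equation}
where $C(\cdot)$ is a nondecreasing function depending only on $s$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:ODE}, it suffices to prove \eqref{LS} for a solution that exists on $K$. Since $\bar ue^{i\Phi}=\overline{W_t}$, equation \eqref{ODE} gives $d\Phi=2\Re(\overline W\,dh)-|W|^2\,dx$ for each fixed $t$. Thus, for $x\in K$,
\begin{equation}\label{flux}
\Phi(t,x)+\int_a^x|W(t)|^2\,dy=\Phi(t,a)+2\Re\int_a^x\overline{W(t)}\,dh.
\end{equation}
Set
\[
A^2=\sup_{x\in K}\|\bu(x)\|^2+\sup_t\|W(t)\|_{L^2(K)}^2,\qquad N=1+A,\qquad\delta=\|q_0\|_K.
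\]
For $J\subset K$, let $w_J$ be the $L^2$ norm of $W$ over $[0,T]\times J$. By \eqref{Sob}, \eqref{Young}, and \eqref{Lip},
\[
\ang\bu_J\lesssim\bigl(1+N\ang\bu_J\bigr)\ang h_J+|J|^{\frac12}w_J.
\]
Hence there is $c=c(s)>0$ such that
\begin{equation}\label{short}
N\ang h_J\le c\quad\Longrightarrow\quad\ang\bu_J\lesssim\ang h_J+|J|^{\frac12}w_J.
\end{equation}

Working from left to right, divide $[a,x]$ into intervals $J$ that are maximal subject to
\[
N\ang h_J\le c\qtq{and}|J|\le N^{-2}.
\]
There are finitely many of them, and $\sum\ang h_J^2\le\delta^2$ because $|J|\le1$. On each one,
\begin{gather*}
\Bigl|\int_J\overline{W(t)}\,dh\Bigr|\lesssim\Bigl(\min_J|W(t)|+\ang{W(t)}_J\Bigr)\ang h_J,\\
\ang{W(t)}_J\lesssim N^2\ang\bu_J\lesssim N^2\ang h_J+Nw_J.
\end{gather*}
For every $J$ but the last, one of the two constraints is an equality. If it is the first, then $\min_J|W(t)|\le A\lesssim N^2\ang h_J$. If it is the second, then $\min_J|W(t)|\le N\|W(t)\|_{L^2(J)}$. On the last interval we simply use $|W|\le A$. Summing with the Cauchy--Schwarz inequality and returning to \eqref{flux}, we find
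\[
A^2\lesssim\|\bu(a)\|^2+(1+A)^2\delta^2+(1+A)A\delta.
\]
Therefore $A\lesssim\|\bu(a)\|+\delta$, provided $\delta\le\delta_0(s)$. In general, $K$ can be split into at most $1+\eta^2/\delta_0^2$ intervals on which this smallness holds. Iteration then gives $A\le C(\eta)\eta$.

It remains to bound $q(t)$. Choose $\ell=\ell(\eta)\le1$ so that $N\ell^{s-1/2}\eta\le c$. When $|J|\le\ell$, \eqref{short} and \eqref{Lip} give $\tn{e^{i\Phi(t)}}_J\le C(\eta)$. By \eqref{q}, \eqref{Sob}, and \eqref{Young}, it follows that
\[
\|q(t)\|_J\le C(\eta)\bigl(\|q_0\|_J+\|W(t)\|_{L^2(J)}\bigr).
\]
Now apply \eqref{patch} to the intervals $K\cap[j\ell/2,\,j\ell/2+\ell]$ with $j\in\Z$.
\end{proof}

Let $q_0\in H^{s-1}(\R)$. We call a solution of \eqref{ODE} on $\R$ \emph{causal} if $\|\bu(x)\|\to0$ as $x\to-\infty$. Letting $a\to-\infty$ in \eqref{LS}, we see that causal solutions satisfy
\begin{equation}\label{causal}
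\sup_{x<b}\|\bu(x)\|+\sup_t\Bigl(\|W(t)\|_{L^2(-\infty,b)}+\|q(t)\|_{(-\infty,b)}\Bigr)\le C\|q_0\|_{(-\infty,b)}
\end{equation}
for all $b\le\infty$. Here $C$ depends only on $s$ and an upper bound for $\|q_0\|_\R$. In particular, $q(t)\in H^{s-1}(\R)$ for every $t\in[0,T]$.

\begin{lemma}\label{L:compact}
Suppose $q_{0,n}\to q_0$ in $H^{s-1}(\R)$ and that $\bu_n$ are causal solutions with data $q_{0,n}$. Then a subsequence converges in $H^s_{\rm loc}(\R;\cH)$ to a causal solution with data $q_0$. Moreover, every $q_0\in H^{s-1}(\R)$ admits a causal solution.
\end{lemma}

\begin{proof}
We claim that $\{\bu_n(0)\}$ is precompact in $\cH$. Given $\eps>0$, use \eqref{causal} to choose $a<0$ so that $\|\bu_n(a)\|\le\eps$ for all $n$. By \eqref{causal} and \eqref{Lip}, both $\bu_n$ and $e^{i\Phi_n}$ are bounded in $H^s([a,0];\cH)$. Choose a smooth $g$ with $\|g-q_0\|_{[a,0]}$ sufficiently small. Then \eqref{Young} shows that, for large $n$, the vector $\bu_n(0)$ lies within $2\eps$ of
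\[
\int_a^0e^{i\Phi_n}(g-W_n)\,dx.
\]
These functions of $t$ are bounded in $W^{1,1}(0,T)$, which embeds compactly in $\cH$. This proves the claim.

Pass to a subsequence along which $\bu_n(0)$ converges. The same argument applies at every point $x=-j$, so by diagonalization we may assume that $\bu_n(-j)$ converges for all integers $j\ge0$. Proposition~\ref{P:LS} now gives convergence to a solution on every compact interval, and the limit is causal by \eqref{causal}.

For data in $C_c^\infty$, a causal solution is obtained by taking $\bu=0$ to the left of the support. The final assertion follows by density.
\end{proof}

\section{Transfer matrices and the Pr\"ufer angle}\label{S:Lax}

In Sections~\ref{S:Lax}--\ref{S:unique} we assume $s<1$. Nothing is lost by this, because a causal solution for $s=1$ is also a causal solution for $s=\frac34$.

Given $q=h'$ and $\lambda\in\C$, write $k=\lambda^2$ and consider the Kaup--Newell system
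\begin{equation}\label{KN}
\psi_x=U\psi,\qquad U=\begin{bmatrix}-ik&\lambda q\\-\lambda\bar q&ik\end{bmatrix},
\end{equation}
interpreted as in Lemma~\ref{L:ODE}. For $K=[a,b]$, let $X(K;\lambda,q)$ be the matrix that sends $\psi(a)$ to $\psi(b)$. It has determinant one, is unitary for real $\lambda$, and is entire in $\lambda$ by Picard iteration. Moreover,
\begin{equation}\label{sym}
X(-\lambda)=\sigma_3X(\lambda)\sigma_3\qtq{and}\overline{X(\bar\lambda)}=\sigma_2X(\lambda)\sigma_2.
\end{equation}

When $\lambda=i\nu$ with $\nu>0$, the system preserves vectors of the form $\psi=(\chi,\bar\chi)$. The \emph{Pr\"ufer angle} of a nonzero solution of this form is a continuous branch of $\theta=2\arg\chi$. Define
\[
\Theta(K;\nu,q)=\sup\bigl|\theta(b)-\theta(a)-2\nu^2|K|\bigr|,
\]
where the supremum is over all such solutions.

\begin{proposition}\label{P:phase}
For every $q\in H^{s-1}(\R)$,
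\[
\lim_{r\to0}\ \sup_K\ \frac1r\int_r^{2r}\min\{1,\Theta(K;\nu,q)\}\,d\nu=0,
\]
where $K$ ranges over all compact intervals.
\end{proposition}

We measure the size of $q=h'$ at length scale $\ell$ by the seminorm
\[
\cE_\ell(q)=\sup\Bigl(\ell^{-1}\sum_J\ang h_J^2\Bigr)^{\frac12}.
\]
The supremum is over finite families of non-overlapping intervals of length at most $\ell$ in the domain of $q$.

\begin{lemma}\label{L:E}
We have $\cE_\ell(q)\lesssim\|q\|_{L^2}$ for all $\ell>0$. If $q\in H^{s-1}(\R)$, then $\cE_\ell(q)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Sob}. For $\ell\ge1$, \eqref{long} gives $\cE_\ell(q)\lesssim\|q\|_{H^{s-1}}$. It therefore suffices to prove the second claim for the dense set of $q=h'$ with $h\in C_c^\infty$. For these, $\cE_\ell(q)\le\ell^{s-1}[h]_\R$.
\end{proof}

\begin{lemma}\label{L:Jost}
There is $\eps_0>0$ with the following property. Suppose that $\lambda\ne0$ and $\cE_{1/|k|}(q)\le\eps\le\eps_0$, and set $M=e^{ik|K|}X(K;\lambda,q)$.
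\begin{itemize}
\item[(i)] If $\Im k\ge\frac12|k|$, then $|M|\lesssim1$, $|M_{11}-1|\lesssim\eps^2$, and $|M_{12}|\lesssim\eps$.
\item[(ii)] If $\frac\pi4\le\arg\lambda\le\frac\pi2$, then $|M_{11}|\ge e^{-C_0\eps^2}$, where $C_0=C_0(s)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\psi$ solves \eqref{KN}, then $f=e^{ik(x-a)}\psi$ satisfies $f(b)=Mf(a)$ and
\begin{equation}\label{f}
df_1=\lambda f_2\,dh,\qquad df_2=2ikf_2\,dx-\lambda f_1\,d\bar h.
\end{equation}
Divide $K$ into $\lceil|k||K|\rceil$ equal intervals $J_j=[x_j,x_{j+1}]$, where $x_0=a$. Set
\[
\alpha_j=|\lambda|\ang h_{J_j},\qquad y_j=|f_1(x_j)|,\qquad z_j=|f_2(x_j)|.
\]
Then $\sum\alpha_j^2\le\eps^2$.

On $J=J_j$, let $g=e^{-2ik(x-x_j)}f_2$. Since $|k||J|\le1$, we have $\tn{e^{\pm2ik(x-x_j)}}_J\lesssim1$. Thus \eqref{Young} gives $\ang{f_1}_J\lesssim\alpha_j\tn g_J$ and $\ang g_J\lesssim\alpha_j\tn{f_1}_J$. For small $\eps_0$, these and \eqref{Sob} imply
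\begin{equation}\label{block}
\ang{f_1}_J\lesssim\alpha_jz_j+\alpha_j^2y_j\qtq{and}\ang g_J\lesssim\alpha_jy_j+\alpha_j^2z_j.
\end{equation}
If there is only one interval, both parts of the lemma follow from \eqref{block}. We may therefore assume that $\frac12\le|k||J_j|\le1$.

(i) Here $|e^{2ik|J_j|}|\le e^{-1/2}$, so \eqref{block} gives $z_{j+1}\le\frac23z_j+C\alpha_jy_j$. Hence $\|z\|_{\ell^2}\lesssim z_0+\eps\max_jy_j$. Summing the first bound in \eqref{block} now yields
\[
\max_j|f_1(x_j)-f_1(a)|\lesssim\eps z_0+\eps^2\max_jy_j.
\]
It follows that $\max_jy_j\lesssim y_0+\eps z_0$, and all three estimates follow.

(ii) Take $f(a)=e_1$ and let $D=|f_1|^2-|f_2|^2$. By \eqref{f},
\[
dD=4\Re\lambda\,\Bigl[\Re\bigl(\bar f_1f_2\,dh\bigr)+2\Im\lambda\,|f_2|^2\,dx\Bigr].
\]
Suppose that $D(x_j)>0$, so that $z_j<y_j$. On $J=J_j$, \eqref{block} gives
\[
\tn{f_1}_J\lesssim y_j,\qquad\tn{f_2}_J\lesssim z_j+\alpha_jy_j,\qquad|f_2|^2\ge cz_j^2-C\alpha_j^2y_j^2.
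\]
Also $\Re\lambda\ge0$ and $|J|\Im\lambda\sim|\lambda|^{-1}$. Using \eqref{Young} and adjusting the constants, we obtain
\[
D(x_{j+1})-D(x_j)\ge\frac{\Re\lambda}{|\lambda|}\bigl(cz_j^2-C\alpha_j^2y_j^2\bigr)\ge-C\alpha_j^2D(x_j).
\]
The last step uses $y_j^2=D(x_j)+z_j^2$ and $C\alpha_j^2\le c$. By induction,
\[
|M_{11}|^2\ge D(b)\ge\prod_j(1-C\alpha_j^2)\ge e^{-2C\eps^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:phase}]
Let $\eps>0$ be small. By Lemma~\ref{L:E}, for all small $r$ we have $\cE_{1/|k|}(q)\le\eps$ at every nonzero point $\lambda$ of the closed sector
\[
\Sigma=\{\lambda:|\lambda|\le3r,\ \tfrac\pi4\le\arg\lambda\le\tfrac\pi2\}.
\]
Fix $K=[a,b]$ and consider $M_{11}$ for the interval $[a,x]$ as a function of $(\lambda,x)\in\Sigma\times K$. It is continuous, equals one when $\lambda=0$ or $x=a$, and never vanishes, by Lemma~\ref{L:Jost}(ii). So it has a continuous logarithm $L(\lambda,x)$ with $L(\lambda,a)=0$. This logarithm is holomorphic in $\lambda$ and satisfies $\Re L\ge-C_0\eps^2$. At $\lambda_0=re^{i\pi/3}$, Lemma~\ref{L:Jost}(i) applies for every $x$, and so $|L(\lambda_0,b)|\lesssim\eps^2$.

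The function $F=L(\cdot,b)+2C_0\eps^2$ has positive real part. Thus $\Re\sqrt F$ is continuous on $\Sigma$, harmonic in its interior, and at least $|F/2|^{1/2}$. Harmonic measure from $\lambda_0$ has a positive continuous density on the boundary segment $i[r,2r]$. By scaling, this density is $\gtrsim1/r$. Hence
\begin{equation}\label{Kol}
\frac1r\int_r^{2r}|L(i\nu,b)|^{\frac12}\,d\nu\lesssim\eps+\Re\sqrt{F(\lambda_0)}\lesssim\eps.
\end{equation}

For $\lambda=i\nu$, the transfer matrix has second row $(\overline{X_{12}},\overline{X_{11}})$, so $|X_{11}|^2-|X_{12}|^2=1$. Any nonzero solution $(\chi,\bar\chi)$ therefore satisfies
\[
\chi(x)=X_{11}\chi(a)+X_{12}\overline{\chi(a)}=\chi(a)\,e^{i\nu^2(x-a)+L(i\nu,x)}\bigl(1+\omega(x)\bigr),
\]
where $\omega$ is continuous, $\omega(a)=0$, and $|\omega|^2=1-e^{-2\Re L}<1$. In particular, $1+\omega$ stays in the right half-plane, and $|\arg(1+\omega)|\le\frac\pi2|\omega|\le\frac\pi2|2L|^{1/2}$. This shows that
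\[
\min\{1,\Theta(K;\nu,q)\}\lesssim|L(i\nu,b)|^{\frac12}.
\]
The proposition now follows from \eqref{Kol}.
\end{proof}

We close this section with the time part of the Lax pair. Given a solution of \eqref{ODE} and $\lambda\neq0$, define $Y(t,x)$ by
\[
Y_t=VY,\quad Y(0,x)=\mathrm{Id},\qquad V=\frac i2\Bigl(|u|^2-\frac1{2k}\Bigr)\sigma_3+\frac i{2\lambda}\begin{bmatrix}0&u\\\bar u&0\end{bmatrix}.
\]
Since $x\mapsto V(\cdot,x)$ is continuous into $L^1(0,T)$, the matrix $Y$ is jointly continuous. Removing the term $\frac i2|u|^2\sigma_3$ produces a second copy of \eqref{KN}:
\begin{equation}\label{dual}
Y(t,x)=e^{i\Phi\sigma_3/2}X\bigl([0,t];\zeta,\bp(x)\bigr),\qtq{where}\zeta=\frac1{2\lambda}\qtq{and}\bp=ie^{-i\Phi}\bu.
\end{equation}

\begin{lemma}
Every solution of \eqref{ODE} on $K=[a,b]$ satisfies
\begin{equation}\label{ZC}
Y(t,b)\,X(K;\lambda,q_0)=X(K;\lambda,q(t))\,Y(t,a)\quad\text{for all }0\le t\le T.
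\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{P:LS} and Lemma~\ref{L:ODE}, both sides depend continuously on $q_0$ when $\bu(a)$ is fixed. So we may assume that $q_0$ is smooth. Then $\bu\in C^1(K;\cH)$, and $q$ is jointly continuous and absolutely continuous in $t$. The equations $u_x=q$ and $q_t=-u+i|u|^2q$ give $U_t-V_x+[U,V]=0$.

Let $\Psi(t,x)=Y(t,x)X([a,x];\lambda,q_0)$. Then $R=\Psi_x-U\Psi$ solves $R_t=VR$ and vanishes at $t=0$. Hence $R\equiv0$, which gives \eqref{ZC}.
\end{proof}

\section{Tightness}\label{S:tight}

We now show that nothing escapes to $x=+\infty$.

\begin{proposition}\label{P:tight}
Every causal solution satisfies $\|\bu(x)\|\to0$ as $x\to+\infty$.
\end{proposition}

\begin{proof}
By \eqref{causal}, $A:=\sup_x\|\bu(x)\|$ is finite and $W\in L^2([0,T]\times\R)$. Choose $b_j\to\infty$ so that $\|W(\cdot,b_j)\|\to0$ and $\|\bu(b_j)\|^2$ converges, say to $m$. Let $a_j=-j$ and $K_j=[a_j,b_j]$. Since $W(0,x)=0$ and $|W_t|=|u|$, we have
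\begin{equation}\label{Wsmall}
\sup_t|W(t,x)|^2\le2\|W(\cdot,x)\|\,\|\bu(x)\|\to0\quad\text{along $x=a_j$ and $x=b_j$.}
\end{equation}

Let $\lambda=i\nu$, and let $\psi$ be a nonzero solution of \eqref{KN} with potential $q_0$ and $\psi_2=\bar\psi_1$. The matrix $V$ also preserves such vectors, so $Y(t,x)\psi(x)=(\chi,\bar\chi)$ for a continuous nonvanishing function $\chi$ on the strip $[0,T]\times\R$. Choose a continuous branch of $\theta=2\arg\chi$ on this strip. By \eqref{ZC}, $\theta(t,\cdot)$ is a Pr\"ufer angle for $q(t)$. Writing $\Delta(x)=\theta(T,x)-\theta(0,x)$, we deduce that
\begin{equation}\label{rect}
|\Delta(b_j)-\Delta(a_j)|\le\Theta(K_j;\nu,q_0)+\Theta(K_j;\nu,q(T)).
\end{equation}

On the other hand, the equation $Y_t=VY$ gives
\[
\theta_t=|u|^2+\frac1{2\nu^2}+\frac1\nu\Im\bigl(ue^{-i\theta}\bigr).
\]
Thus $\theta-\Phi$ has total variation at most $\frac1{2\nu^2}+\frac A\nu$ in $t$. Writing $ue^{-i\theta}=W_te^{-i(\theta-\Phi)}$ and integrating by parts, we find
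\[
\Bigl|\Delta(x)-\|\bu(x)\|^2-\frac T{2\nu^2}\Bigr|\le\frac1\nu\Bigl(1+\frac1{2\nu^2}+\frac A\nu\Bigr)\sup_t|W(t,x)|.
\]
Fix $r>0$. By \eqref{Wsmall} and causality, $\Delta(b_j)-\Delta(a_j)\to m$ uniformly for $\nu\in[r,2r]$. Averaging \eqref{rect} therefore gives
\[
\min\{1,m\}\le\sum_{t\in\{0,T\}}\sup_K\frac1r\int_r^{2r}\min\{1,\Theta(K;\nu,q(t))\}\,d\nu.
\]
Both $q_0$ and $q(T)$ lie in $H^{s-1}(\R)$. Sending $r\to0$ and using Proposition~\ref{P:phase}, we conclude that $m=0$. Finally, \eqref{LS} gives
\[
\sup_{x\ge b_j}\|\bu(x)\|\le C\bigl(\|\bu(b_j)\|+\|q_0\|_{[b_j,\infty)}\bigr)\to0.\qedhere
\]
\end{proof}

\section{Uniqueness}\label{S:unique}

\begin{proposition}\label{P:unique}
Two causal solutions $\bu$ and $\tilde\bu$ with the same data $q_0\in H^{s-1}(\R)$ coincide.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:E}, we may choose $b$ so negative that $\cE_\ell(\bp(b))$ and $\cE_\ell(\tilde\bp(b))$ are at most $\eps_0$ for every $\ell$. By Lemma~\ref{L:ODE}, it suffices to prove that $\bu(b)=\tilde\bu(b)$. Fix $t\in(0,T]$ and set
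\[
Z(\zeta)=X\bigl([0,t];\zeta,\bp(b)\bigr),\qquad\tilde Z(\zeta)=X\bigl([0,t];\zeta,\tilde\bp(b)\bigr),\qquad G=Z\tilde Z^{-1}.
\]
The function $G$ is entire, is unitary on the real axis, and has order at most two by Gr\"onwall's inequality.

We claim that $G$ is bounded on the ray $\arg\zeta=-\frac\pi3$. Write $\beta=t|\Im\zeta^2|$. Lemma~\ref{L:Jost}(i) and \eqref{sym} give
\begin{equation}\label{big}
|Z|+|\tilde Z|\lesssim e^\beta.
\end{equation}
On this ray, $\lambda=1/(2\zeta)$ has argument $\frac\pi3$. When $|\zeta|$ is large, Lemma~\ref{L:E} allows us to apply Lemma~\ref{L:Jost}(i) to each of $q_0$, $q(t)$, and $\tilde q(t)$ on any interval. In particular, the vectors
\[
f_a=e^{ik(b-a)}X([a,b];\lambda,q_0)\,e_1
\]
satisfy $\frac12\le|f_a|\lesssim1$. Let $f$ be a limit point of these vectors as $a\to-\infty$. By \eqref{ZC},
\[
|Y(t,b)f_a|=\bigl|e^{ik(b-a)}X([a,b];\lambda,q(t))\,Y(t,a)e_1\bigr|\lesssim|Y(t,a)e_1|.
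\]
Causality gives $Y(t,a)\to e^{-i\zeta^2t\sigma_3}$ as $a\to-\infty$, and $\Im\zeta^2<0$. The same reasoning applies to $\tilde\bu$ with the same vector $f$. In view of \eqref{dual}, we obtain
\begin{equation}\label{small}
|Zf|+|\tilde Zf|\lesssim e^{-\beta}.
\end{equation}
Let $S\in SU(2)$ have first column $f/|f|$, so that $G=(ZS)\operatorname{adj}(\tilde ZS)$. Each term in this matrix product pairs an entry from the first column of one of $ZS$, $\tilde ZS$ with an entry from the second column of the other. The claim therefore follows from \eqref{big} and \eqref{small}.

By \eqref{sym}, $G$ is bounded on all six rays $\arg\zeta\in\frac\pi3\Z$. The theorems of Phragm\'en--Lindel\"of and Liouville now give $G\equiv G(0)=\mathrm{Id}$. Comparing derivatives at $\zeta=0$ shows that $\bp(b)$ and $\tilde\bp(b)$ have the same integral over $[0,t]$. Since $t$ was arbitrary, $\bp(b)=\tilde\bp(b)$. Finally, $\Phi=\int_0^t|\bp|^2$ and $\bu=-ie^{i\Phi}\bp$, so $\bu(b)=\tilde\bu(b)$.
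\end{proof}

\section{The energy}\label{S:energy}

We return to the range $\frac12<s\le1$. For $b\in\Z\cup\{\infty\}$, write
\[
E_b(v)=\int_{-\infty}^b|v|^2\,dx+P_b(v),\qtq{where}P_b(v)=\tfrac12\Im\int_{-\infty}^b|v|^2\bar v\,dv.
\]
Thus $E_\infty$ is the energy \eqref{energy}. Although $P_b$ has no sign, it can be controlled when $v'$ ranges over a compact set.

\begin{lemma}\label{L:coercive}
\textup{(i)} Let $Q\subset H^{s-1}(\R)$ be precompact. If $v\in H^s_{\rm loc}(\R)\cap L^2(-\infty,b)$ and $v'\in Q$, then
\[
|P_b(v)|\le\tfrac12\|v\|_{L^2(-\infty,b)}^2+C_Q,
\]
with $C_Q$ independent of $b$.

\textup{(ii)} Suppose $v_n$ is bounded in $H^s(\R)$ and $v_n'$ converges in $H^{s-1}$. Then $v_n$ converges uniformly, and weakly in $H^s$, to some $v$. Moreover, $P_\infty(v_n)\to P_\infty(v)$.
\end{lemma}

\begin{proof}
Let $J$ range over the intervals $[j,j+1]\subset(-\infty,b]$ with $j\in\Z$, and set $B^2=\sum\tn v_J^2$. Then
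\[
\sum\ang v_J^2\lesssim\|v'\|_{H^{s-1}}^2\qtq{and}B\lesssim\|v\|_{L^2(-\infty,b)}+\|v'\|_{H^{s-1}}.
\]
Applying \eqref{Young} to $|v(x)|^2=2\Re\int_{-\infty}^x\bar v\,dv$, we get
\begin{equation}\label{GN}
\sup_J\tn v_J^2\lesssim B\,\|v'\|_{H^{s-1}}.
\end{equation}
For an integer $R\ge1$, we separate the intervals inside $[-R,R]$ from the rest to obtain
\[
|P_b(v)|\lesssim\sum\tn v_J^3\ang v_J\lesssim_QRB^{\frac32}+B^2\sup_{q\in Q}\bigl(\|q\|_{(-\infty,-R]}+\|q\|_{[R,\infty)}\bigr).
\]
The supremum tends to zero as $R\to\infty$. This proves (i).

For (ii), apply \eqref{GN} to $v_n-v_m$. This produces a limit $v\in H^s$ with $\sup_J\tn{v_n-v}_J\to0$. By \eqref{Young},
\[
|P_\infty(v_n)-P_\infty(v)|\lesssim\sum\tn{v_n-v}_J\bigl(\tn{v_n}_J+\tn v_J\bigr)^3\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:energy}
Let $u_0\in C_c^\infty(\R)$ and let $u$ be the causal solution with $q_0=u_0'$. Then $E_b(u(t))\le E(u_0)$ for all $t\in[0,T]$ and all sufficiently large integers $b$.
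\end{lemma}

\begin{proof}
The solution vanishes to the left of the support of $u_0$, so $u=\int_{-\infty}^xq$ and $u(0)=u_0$. By \eqref{q}, both $q$ and $u$ are jointly continuous. Hence so are $q_t=-u+i|u|^2q$ and $u_t$. Multiplying \eqref{FL} by $2\bar u_t$ and taking real parts gives
\[
\partial_t\Bigl[|u|^2+\tfrac12|u|^2\Im(\bar uu_x)\Bigr]+\partial_x\Bigl[|u_t|^2-\tfrac12|u|^2\Im(\bar uu_t)\Bigr]=0.
\]
For large $b$ we have $u(0,b)=0$. Thus, at $x=b$,
\[
\sup_{[0,t]}|u|^2\le2\|\bu(b)\|\,\|u_t\|_{L^2(0,t)},\qtq{and so}\tfrac12\int_0^t|u|^3|u_t|\le\|\bu(b)\|^2\int_0^t|u_t|^2.
\]
By Proposition~\ref{P:tight}, $\|\bu(b)\|\le1$ for large $b$. The total flux through $x=b$ is then nonnegative, which proves the lemma.
\end{proof}

\section{Proofs of the main theorems}\label{S:end}

Negative times will be handled with the symmetry
\begin{equation}\label{reflect}
u(t,x)\mapsto\overline{u(-t,-x)},
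\end{equation}
which preserves \eqref{FL}, \eqref{BC}, and $E$.

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Take $T=1$. By Lemma~\ref{L:compact} and Proposition~\ref{P:unique}, each $q_0\in H^{s-1}$ has exactly one causal solution. It satisfies \eqref{BC} by Proposition~\ref{P:tight}.

Suppose that $q_{0,n}\to q_0$ in $H^{s-1}$. Lemma~\ref{L:compact} and uniqueness show that $\bu_n\to\bu$ in $H^s_{\rm loc}(\R;\cH)$. Hence $q_n\to q$ in $C([0,1];H^{s-1}(K))$ for every compact $K$. Moreover, \eqref{LS} and \eqref{causal} give
\begin{multline*}
\limsup_{n\to\infty}\ \sup_{0\le t\le1}\Bigl(\|q_n(t)\|_{(-\infty,-R]}+\|q_n(t)\|_{[R,\infty)}\Bigr)\\
\le C\Bigl(\|q_0\|_{(-\infty,-R]}+\|q_0\|_{[R,\infty)}+\|\bu(R)\|\Bigr),
\end{multline*}
with $C$ independent of $R$. The right-hand side tends to zero as $R\to\infty$, and it also bounds the tails of $q$. By \eqref{patch}, we conclude that $q\in C([0,1];H^{s-1}(\R))$ and that $q_n\to q$ in this space.

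In particular, the causal solution is an $s$-solution on $[0,1]$. Conversely, every $s$-solution on $[0,T]$ with $T\le1$ is causal, and so is unique. Iteration in time and \eqref{reflect} give the global statements.

When $s=1$, we may use \eqref{q} to rewrite \eqref{flux} as
\[
\Phi(t,b)+\int_a^b|q(t)|^2\,dx=\Phi(t,a)+\int_a^b|q_0|^2\,dx.
\]
Conservation of $\|q(t)\|_{L^2}$ now follows from \eqref{BC}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Uniqueness follows from Theorem~\ref{T:crit}. For the remaining claims, suppose first that $s\le1$.

Choose $u_{0,n}\in C^\infty_c$ converging to $u_0$ in $H^s$. Let $u_n$ and $u$ be the $s$-solutions with data $u_{0,n}'$ and $u_0'$. By Theorem~\ref{T:crit}, the set $\{q_n(t):n\ge1,\ 0\le t\le1\}$ is precompact in $H^{s-1}$. Combine Lemmas~\ref{L:coercive}(i) and~\ref{L:energy}, and let $b\to\infty$. This shows that $u_n(t)$ is bounded in $H^s$ and that $E(u_n(t))\le E(u_{0,n})$ for $0\le t\le1$.

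By Lemma~\ref{L:coercive}(ii), $u_n(t)$ converges uniformly for each such $t$. The limit is a representative of $u$ with $u(0)=u_0$, $u(t)\in H^s$, and $u(t)'=q(t)$. Weak lower semicontinuity of the $L^2$ norm gives $E(u(t))\le E(u_0)$. By \eqref{reflect}, the same holds for $-1\le t\le0$.

An element of $H^s$ is determined by its derivative, and the flow of Theorem~\ref{T:crit} is a group by uniqueness. Thus $u(t)\in H^s$ for all $t\in\R$. Running the flow back from $u(t)$ to $u_0$ shows that $E$ is conserved.

Now let $u_{0,n}\to u_0$ be any convergent sequence in $H^s$, and let $t_n\to t$. Then $q_n(t_n)\to q(t)$ in $H^{s-1}$, and
\[
E(u_n(t_n))=E(u_{0,n})\to E(u_0)=E(u(t)).
\]
By Lemma~\ref{L:coercive}, $u_n(t_n)$ is bounded in $H^s$ and converges weakly to $u(t)$, and the quartic parts of the energies converge. Hence the $L^2$ norms converge too, and $u_n(t_n)\to u(t)$ in $H^s$.

Finally, suppose the theorem holds at some regularity $\sigma\ge1$, and let $\sigma<s\le\sigma+1$. As $H^\sigma$ is an algebra, $e^{i\Phi(t)}-1$ and $W(t)$ lie in $H^\sigma$ and depend continuously on $(t,u_0)$. Since $H^\sigma\cdot H^{s-1}\subset H^{s-1}$, formula \eqref{q} shows that $q(t)$ lies in $H^{s-1}$ and depends continuously on $(t,u_0)\in\R\times H^s$. Induction covers all $s>1$.
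\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ill}]
We may assume $T\le1$ and $\sigma<0$. By Theorem~\ref{T:main} and approximation in $H^1$, it suffices to construct compactly supported Lipschitz data. These data will trace out a long thin rectangle in $\C$.

\emph{Step 1: The data.} For large $n$, let $\delta=e^{-n^3}$ and
\[
g_1(x)=\min\bigl\{1,\ n^{-3}\log_+(1/|x|)\bigr\}.
\]
Let $g_2$ be the continuous function that vanishes outside $[-\delta,2]$, equals one on $[\delta,1]$, and is affine on the two remaining intervals. The function $g_1$ is the trace of a radial function on $\R^2$ whose $H^1$ norm is $O(n^{-3/2})$. Also $|\hat g_2(\xi)|\lesssim\min\{1,|\xi|^{-1},\delta^{-1}\xi^{-2}\}$, which gives $\|g_2\|_{H^{1/2}}\lesssim n^{3/2}$. Therefore
\[
g:=ng_1+in^{-2}g_2\qtq{satisfies}\|g\|_{H^{1/2}}\lesssim n^{-\frac12}.
\]
As $x$ runs from $-1$ to $2$, the function $g$ passes through the vertices $0$, $n$, $n+in^{-2}$, $in^{-2}$, $0$ along straight segments.

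We take $u_0(x)=g(2+x/\rho)$, where $\rho=\rho(n)\le\frac13$ will be chosen in Step~2. Then $u_0$ is supported in $[-3\rho,0]$, and
\[
\|u_0\|_{H^{1/2}}\lesssim n^{-\frac12},\qquad\|q_0\|_{L^1}\le3n.
\]
For $t\ge0$, the corresponding solution $u$ vanishes on $x\le-1$.

\emph{Step 2: The initial transfer matrix.} Let $\lambda=n^{-1/2}e^{-i\pi/4}$, so that $k=-i/n$ and $\zeta^2=in/4$. Set $\beta=\lambda n^{-2}$. Rescaling $[-3\rho,0]$ to $[-1,2]$ multiplies the diagonal entries in \eqref{KN} by $\rho$. So as $\rho\to0$, the matrix $X([-3\rho,0];\lambda,q_0)$ converges to
\[
X_*=e^{-i\beta\sigma_1}e^{-i\lambda n\sigma_2}e^{i\beta\sigma_1}e^{i\lambda n\sigma_2}.
\]
Since $\sigma_1$ and $\sigma_2$ anticommute,
\[
X_*e_2=e^{-i\beta\sigma_1}\left(\cos\beta\,e_2+i\sin\beta\begin{bmatrix}\cos2\lambda n\\\sin2\lambda n\end{bmatrix}\right).
\]
As $n\to\infty$, both entries of this vector have modulus $(\frac12+o(1))n^{-5/2}e^{\sqrt{2n}}$. Choose $\rho$ so that $|X([-3\rho,0];\lambda,q_0)-X_*|\le1$.

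For $0\le b\le\sqrt n$, enlarging the interval to $[-1,b]$ only introduces diagonal factors with entries $1+o(1)$. Hence, for large $n$,
\begin{equation}\label{tilt}
f:=X([-1,b];\lambda,q_0)\,e_2\qtq{satisfies}|f_1|\ge\tfrac12|f|\ge1.
\end{equation}

\emph{Step 3: A lower bound on the flux.} From \eqref{flux} and $|W|\le\|\bu\|$, we get first $\sup_x\|\bu(x)\|\le6n$ and then $\|W(T)\|_{L^2}\le6n$. By \eqref{q}, it follows that $\|q(T)\|_{L^1(-1,b)}\lesssim n^{5/4}$. Gr\"onwall's inequality then gives
\[
|X([-1,b];\lambda,q(T))|\le\exp(Cn^{3/4}).
\]
Since $Y(T,-1)e_2=e^{-nT/4}e_2$, identity \eqref{ZC} yields
\begin{equation}\label{decay}
|Y(T,b)f|\le\exp\bigl(Cn^{3/4}-nT/4\bigr).
\end{equation}

Suppose that $\|\bu(b)\|\le\eps_1$, where $\eps_1>0$ is a sufficiently small absolute constant. Then \eqref{dual}, \eqref{tilt}, and Lemmas~\ref{L:E} and~\ref{L:Jost}(i), used with $s=\frac34$, give
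\[
|Y(T,b)f|\ge e^{nT/4}\bigl(|f_1|-C\eps_1|f|\bigr)\ge\tfrac12.
\]
This contradicts \eqref{decay} once $n$ is large in terms of $T$. Thus, for all such $n$,
\begin{equation}\label{lower}
\|\bu(b)\|>\eps_1\quad\text{for all }0\le b\le\sqrt n.
\end{equation}

\emph{Step 4: Negative Sobolev norms.} For $x>0$ we have $q_0=0$, so $\|\bu'(x)\|=\|W(\cdot,x)\|\le\|\bu(x)\|$. In particular, $\|\bu(x)\|\le e\|\bu(x+1)\|$ for such $x$. Fix a smooth function $\varphi$ that vanishes for $x\le0$ and equals one for $x\ge1$. With all time integrals taken over $[0,T]$,
\[
\|\varphi u\|_{L^2_tH^1}\lesssim\|u\|_{L^2_tL^2(0,\infty)}\lesssim\|\varphi u\|_{L^2_tL^2}.
\]
Interpolating $L^2$ between $H^\sigma$ and $H^1$, and using \eqref{lower}, we conclude that
\[
n^{\frac14}\lesssim\|\varphi u\|_{L^2_tL^2}\lesssim_\sigma\|\varphi u\|_{L^2_tH^\sigma}\lesssim_\sigma\sup_{0\le t\le T}\|u(t)\|_{H^\sigma}.
\]
The data depend on neither $T$ nor $\sigma$, so this proves the theorem.
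\end{proof}

\end{document}
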